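\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Tangle Solutions for Unlinking Four-Plats]{Tangle Solutions for the Unlinking of a Family of Four-Plats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent\textbf{Proof.}\ }
\newcommand{\done}{\hfill$\Box$\smallskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bs}{\smallsetminus}
\newcommand{\wt}{\widetilde}
\newcommand{\sts}{S^1\times S^2}

\begin{document}
\maketitle

\section*{Abstract}

We solve the tangle equations for a single recombination event that converts the four-plat $b(q^2,dq+1)$, $\gcd(d,q)=1$, into two unlinked circles. There are at most two solutions. We deduce this from a theorem that assumes no symmetry: every knot in $L(q^2,dq+1)$ with a longitudinal $\sts$ surgery is simple. This proves the $\sts$ analogue of the Berge Conjecture, due to Greene and Baker--Buck--Lecuona, for the largest of the families of lens spaces that can occur.

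\section{Introduction}

A recombinase can cut one DNA circle into two, or fuse two circles into one. Given the knot types before and after, we would like to list every way in which this could have happened.

In the model of Ernst and Sumners \cite{ES}, the protein exchanges a tangle $P$ for a tangle $R$ and leaves an outside tangle $O$ alone. Buck and Verjovsky Marcotte \cite{BV,BV2} analyzed the resulting equations for the Integrases, with an unknotted substrate and with no assumptions on $O$. For arbitrary four-plats, the Cyclic Surgery Theorem \cite{CGLS} leads to a full solution when $P$ and $R$ are rational tangles at distance at least two \cite{DS}. A single strand exchange is a band surgery, which has distance one, and here the double branched cover of $O$ may be hyperbolic. As noted in \cite{BV}, this leads to the Berge Conjecture.

We consider the case in which the product is the unlink $b(0,1)$, whose double branched cover is $\sts$. Greene \cite{Gr} and Baker, Buck and Lecuona \cite{BBL} conjectured that a knot in $\sts$ with a longitudinal lens space surgery is doubly primitive. The lens spaces that occur are known from work of Lisca \cite{Li} and Rasmussen (see \cite{Gr}). The homology classes of the dual knots are known from work of Cebanu \cite{Ce} and of Greene, Liang and Luecke \cite{GLL}. The knots themselves have been determined only under extra hypotheses: when they are not hyperbolic \cite{BBL,BDH}, when they have tunnel number one \cite{LMP}, and for small winding number (Karatzas, see \cite{GLL}).

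We determine the knots, with no such hypothesis, for the main family of lens spaces. Throughout, $q\geq 3$ and $\gcd(d,q)=1$. The equations are
\begin{tabbing}
\indent\= Before:\ \ \= \kill
\> Before: \> $N(O+P)=b(q^2,dq+1)$\\
\> After: \> $N(O+R)=b(0,1)$,
\end{tabbing}
where $P$ and $R$ are rational tangles at distance one. Our main results are these.

\begin{THM}\label{A}
Every knot in $L(q^2,dq+1)$ with a longitudinal surgery to $\sts$ is simple. Hence every knot in $\sts$ with a longitudinal surgery to $L(q^2,dq+1)$ is doubly primitive.
\end{THM}

\begin{THM}\label{B}
Up to equivalence, the equations have exactly the following solutions:
\begin{enumerate}
\item[1.] one in which $O$ is a sum of two rational tangles;
\item[2.] if $d\not\equiv\pm1 \pmod q$, one in which the double branched cover of $O$ is hyperbolic.
\end{enumerate}
\end{THM}

Ordered by $q$, these lens spaces make up asymptotically four fifths of Lisca's list. They include all those obtained from the genus one fibered knot family of \cite{BBL}, whose members have unbounded volume. We do not prove the conjecture for the other lens spaces on the list, nor the Berge Conjecture in $S^3$.

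Section 2 fixes notation. Section 3 describes the two known solutions and divides the problem into two cases. In Section 4 we show that the monodromy of a hyperbolic solution has exactly two fixed points. In Section 5 we realize the knot as a slice of a symplectic sphere with cusps. In Section 6 this settles the first case. In the second case it shows that a surgery on either fixed point turns the knot into a torus knot in $S^3$. In Section 7 we locate the surgery curve and finish both proofs. Table~1 summarizes the argument.

\section{Tangles, Lens Spaces and Simple Knots}

We allow a tangle to have closed components, and write $\wt O$ for its double branched cover. Adding a rational tangle to $O$ and taking the numerator closure lifts to a Dehn filling of $\wt O$. The \emph{distance} between $P$ and $R$ is the distance between the two filling slopes. Two solutions are \emph{equivalent} if some homeomorphism between their outside tangles extends over the $P$'s and also over the $R$'s.

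Take meridian discs of the two Heegaard solid tori of a lens space, with boundaries meeting minimally. A knot is \emph{simple} if it is the union of one arc in each disc. Each nonzero homology class contains a unique simple knot. Simple knots are one-bridge, so their longitudinal surgery duals are doubly primitive \cite{BDH}.

For independent primitive vectors $\alpha,\beta\in\Z^2$, let $Y(\alpha,\beta)$ be the lens space whose Heegaard solid tori have meridians $\alpha$ and $\beta$. Its first homology has order $|\alpha\wedge\beta|$. We orient it as the link of the toric singularity with cone $\langle\alpha,\beta\rangle$, so that $Y(\alpha,-\beta)=-Y(\alpha,\beta)$. It bounds the minimal resolution $X(\alpha,\beta)$, a linear plumbing of spheres of square at most $-2$. Each sphere corresponds to a ray $v$ in the cone, and its meridian is the curve $v$ on the Heegaard torus. The meridians of the end spheres are the two cores.

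Choose $0<b<q/2$ with $bd\equiv\pm1\pmod q$, and put
\[
a=q-b,\qquad \alpha=(a,q),\qquad \beta=(-b,q),\qquad L=Y(\alpha,\beta).
\]
If $\alpha\wedge(i,j)=1$, then $j\equiv\pm d \pmod q$ and $\beta\wedge(i,j)=1-qj$. Thus $L$ is $L(q^2,dq+1)$ up to orientation. Suitably oriented, its cores have classes $\mu$ and $\mu'=(1\pm dq)\mu$.

Let $r>s$ be coprime, and let $v$ be a primitive vector interior to a cone $\langle\alpha',\beta'\rangle$. We say that $(\alpha',v,\beta')$ has \emph{type $(r,s)$} if
\[
|\alpha'\wedge v|=r,\quad \alpha'\equiv sv \pmod r,\qquad |\beta'\wedge v|=s,\quad \beta'\equiv rv\pmod s.
\]
This says that $\langle\alpha',v\rangle$ and $\langle v,\beta'\rangle$ are isomorphic to the two cones into which $(r,s)$ divides the first quadrant, with $v$ going to the coordinate vectors. Put $v_1=(0,1)$ and $v_2=(1,1)$. Direct substitution shows that, for $n\geq0$,
\begin{equation}\label{types}
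\begin{aligned}
&(\alpha+nb\,v_2,\ v_1,\ \beta)&&\text{has type }(a+nb,\ b),\\
&(-\beta,\ v_2,\ \alpha)&&\text{has type }(q+b,\ b).
\end{aligned}
\end{equation}

\section{The Surgery Problem and its Known Solutions}

From now on, $K\subset L$ is a knot with a longitudinal surgery to $\sts$. Its dual is $K^*\subset\sts$, their common exterior is $M$, and $m$ is the meridian of $K$. A solution of our equations gives such a knot, with $M=\wt O$. We do not use the covering involution until the proof of Theorem~\ref{B}.

\begin{thm}[Ni--Vafaee \cite{NV}; see also \cite{HP}]\label{NV}
If a knot in an L-space has an $\sts$ surgery, then it is Floer simple, its exterior fibers over the circle, and the resulting rational open book supports a tight contact structure.
\end{thm}

Thus $K^*$ is a closed spherical braid. It has $q$ strands, since $|H_1(L)|=q^2$. Theorem~\ref{NV} applies to both orientations of $L$, and we will use both.

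\subsection{Two Homology Classes}

\begin{thm}[Cebanu \cite{Ce}, Greene--Liang--Luecke \cite{GLL}]\label{classes}
The class $[K]$ is $\pm q\mu$ or $\pm dq\mu$.
\end{thm}

We call $[K]=\pm q\mu$ the \emph{first case}. The \emph{second case} is $[K]=\pm dq\mu$ with $d\not\equiv\pm1\pmod q$, that is, with $b\geq2$.

\subsection{Solutions}

In both cases the simple knot has a longitudinal $\sts$ surgery \cite{BBL}. In the first case its dual is a torus knot. In the second its dual lies on the fiber of a genus one fibered knot. The smallest substrate with both solutions is $b(25,11)$, the knot $8_8$.

\begin{lem}\label{nonhyp}
If $M$ is Seifert fibered then $K$ is simple. In the second case $M$ is hyperbolic.
\end{lem}

\pf If $M$ is not hyperbolic, then $K^*$ is a torus knot or a $2$-cable of one, and $L$ is a filling of the exterior of that torus knot \cite{BBL,BDH}. The exceptional fibers of this exterior are sections of $\sts\to S^1$, and they become the cores of $L$. So $K$ has linking number $\pm1/q$ with $\mu$. In the second case this linking number is $\pm d/q$, so $M$ must be hyperbolic.

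If $M$ is Seifert fibered, then $K^*$ and $K$ are torus knots. So $K$ is one-bridge and Floer simple, and such knots are simple \cite[Proposition 3.3]{He}. \done

\section{Fixed Points of the Monodromy}

Knot Floer homology has been used to control fixed points for lens space knots in $S^3$; see for example \cite{SS}. We need the following two results.

\begin{thm}[Rasmussen--Rasmussen \cite{RR}]\label{RR}
Let $N$ have torus boundary and at least two L-space fillings, and let $\tau(N)$ be its Turaev torsion.
\begin{enumerate}
\item[($i$)] Every coefficient of $\tau(N)$ is $0$ or $1$.
\item[($ii$)] If $N(\gamma)$ is an L-space, then $\widehat{HFK}$ of the core has rank at most one in each relative Spin$^c$ structure, and has Euler characteristic $(1-[\gamma])\tau(N)$.
\item[($iii$)] If $H_1(N)=\Z$ and $\partial N$ is incompressible, then a generator of $H_2(N,\partial N)$ has Thurston norm one less than the span of the Alexander polynomial.
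\end{enumerate}
\end{thm}

It is also shown in \cite{RR} that every nontrivial surgery on $K^*$ is an L-space.

\begin{thm}[Ni \cite{Ni}; see also \cite{GS}]\label{Ni}
Let $J$ be a fibered knot of genus $g$ in a closed oriented $3$-manifold. If $\widehat{HFK}(J,g-1;\Z/2)$ has rank $k$, then the monodromy is freely isotopic to a map with at most $k-1$ fixed points.
\end{thm}

In the rest of this section $M$ is hyperbolic. Let $f:S^2\to S^2$ be the pseudo-Anosov monodromy. It permutes the $q$ points of $K^*$ cyclically.

\begin{thm}\label{twofix}
The map $f$ has exactly two fixed points, and each has index $1$.
\end{thm}

\pf Let $C$ be the exterior of the $(q,1)$ torus braid in a solid torus. It fibers, and its monodromy is a rotation of a disc with $q$ holes. Filling the outer boundary of $C$ along the standard longitude gives a solid torus. Glue $C$ to $M$ so that the fibers match and the meridian of this solid torus is $m$. Then $N=M\cup C$ is the exterior of a null-homologous fibered knot $J\subset L$ of genus $q-1$. Infinitely many outer fillings of $C$ are solid tori, so $N$ has infinitely many L-space fillings.

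Grade $H_1(N)$ by intersection with the fiber. Then $\tau(N)$ projects to the Lefschetz zeta function of the monodromy. The Lefschetz number is $2$ on the fiber of $M$ and $1$ on the fiber of $C$. By Theorem~\ref{RR}($i$), $\tau(N)$ has one term of degree $0$ and three terms of degree $1$. By Theorem~\ref{RR}($ii$), the next-to-extremal knot Floer group of $J$ has rank at most $4$. So the monodromy of $J$ has Nielsen number at most $3$.

The center of the rotation and the fixed points of $f$ lie in distinct essential Nielsen classes \cite{JG}. Hence $f$ has at most two fixed points. Their indices are at most $1$ and add up to $2$. \done

\begin{thm}\label{annular}
Let $x,z\subset\sts$ be the orbits of the two fixed points. Let $u\in H^1(\sts\bs(x\cup z);\Z)$ take the value $\pm1$ on the meridian of $x$, and be nonzero on $K^*$. Then $u$ is the class of a fibration of the exterior of $K^*\cup x\cup z$.
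\end{thm}

\pf Blow up the fixed points to circles. This gives a homeomorphism of a closed annulus that preserves a finite measure of full support. It has no interior fixed point. It has none on the boundary either, since a fixed point of $f$ with unrotated prongs has negative index.

Choose the sign of $u$ so that it is positive on $K^*$. The class $u$ determines a lift to the universal cover of the annulus, and its value on a closed orbit is the period times the rotation number. By Franks' form of the Poincar\'e--Birkhoff theorem \cite{Fra}, a lift with one rotation number $\leq0$ and another $\geq0$ has a fixed point. So $u$ is positive on all closed orbits of the suspension flow, including those on the boundary. By Fried \cite{Fri}, such a class is dual to a cross-section of a pseudo-Anosov suspension flow. \done

\section{Symplectic Groundwork}

We now fill both tight contact structures and cap off the pages. This technique goes back to Eliashberg \cite{El} and, for planar pages, to Etnyre \cite{Et}. We use the standard theory of holomorphic spheres in dimension four, as presented in \cite{We}.

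\subsection{A Closed Four-Manifold}

Write $\sts$ as the mapping torus of an area-preserving diffeomorphism $g$ having $K^*$ as an orbit. Arrange that $g^q$ is the identity near the $q$ points and that the nearby orbits have slope $m$. This can be done by twisting in arbitrarily small discs.

When $M$ is hyperbolic we take $g$ to be $C^0$-close to $f$, which is possible by \cite{Si}. Then all orbits of period one lie in prescribed tubular neighborhoods $U_1,U_2$ of the two fixed orbits of $f$. These neighborhoods are disjoint from each other and from $K^*$, and they meet each fiber in a disc.

Let $t:\sts\to\R/\Z$ be the projection, and let $\Omega$ be the closed $2$-form induced by the area form. Near $K^*$ there are coordinates $(\rho,\varphi,\theta)$, with $\varphi,\theta\in\R/\Z$ and $\rho\leq\rho_0$, such that
\[
K^*=\{\rho=\rho_0\},\qquad t=q\theta,\qquad \Omega=d\rho\wedge d\varphi,
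\]
and the $\theta$-circles have slope $m$. Normalize $\rho$ so that $q\rho_0$ is the area of $S^2$. Since $H^2(M;\R)=0$, away from $K^*$ we can write $\Omega=d\eta$, with $\eta=\rho\,d\varphi$ near $K^*$.

Choose $\rho_1>0$ slightly less than $\rho_0$. Let $\gamma\geq0$ be a function equal to a large constant $c$ outside the coordinate region. Inside it, let $\gamma$ be a non-increasing function of $\rho$ which reaches zero with nonzero slope at $\rho_1$ and vanishes for $\rho\geq\rho_1$. For large $S$, consider
\[
\{\gamma\leq\sigma\leq S-\gamma\}\subset\R\times\sts,\qquad \omega=\Omega+d\sigma\wedge dt,
\]
where $\sigma$ is the $\R$ coordinate. Perform a symplectic cut, collapsing the $\theta$-circles where $\rho\geq\rho_1$ and $\sigma\in\{0,S\}$.

The result has two boundary components, each obtained by filling $M$ along $m$. The Liouville forms $\eta+\sigma\,dt$ and $\eta+(\sigma-S)\,dt$ make them concave. The induced forms $\eta\pm\gamma\,dt$ are contact because $c$ is large and $\gamma-\rho\gamma'>0$. They are supported by the rational open book of $K$, one for each orientation of $L$. So they are tight by Theorem~\ref{NV}.

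Every tight contact structure on a lens space comes from Legendrian surgery on its plumbing chain, and is determined up to isotopy by its Spin$^c$ structure \cite{Ho}. After rescaling, we may therefore glue in Stein domains $X_1=X(\alpha,\beta)$ and $X_2=X(\alpha,-\beta)$. This gives a closed symplectic manifold $E$.

We call $\{c+1\leq\sigma\leq S-c-1\}$ the \emph{neck}. Increasing $S$ only lengthens the neck. The neck is foliated by symplectic spheres of square zero, whose class we call $F$. The cylinder over $K^*$ closes up to a symplectic sphere $B$ with $B^2=0$ and $B\cdot F=q$.

A level of the neck divides $E$ into halves $E_i\supset X_i$. Each $E_i$ is $X_i$ with a $2$-handle attached along $K$. The cocore of the handle is $B_i=B\cap E_i$, and $m$ is the framing of $K^*$ that extends over $B_i$.

By McDuff \cite{Mc}, $E$ is a blow-up of a sphere bundle with fiber class $F$. Hence
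\[
F^\perp/F=H_2(E_1)/F\oplus H_2(E_2)/F
\]
is a negative diagonal lattice. Each vector of square $-1$ in it lifts to an exceptional class $\epsilon$ for which $F-\epsilon$ is also exceptional. By positivity of intersections,
\begin{equation}\label{range}
0\leq B\cdot\epsilon\leq q.
\end{equation}

\subsection{Three Model Lattices}

For coprime $r>s\geq1$, the \emph{$(r,s)$ cusp} is the curve $\zeta\mapsto(\zeta^r,\zeta^s)$ in $\C^2$. Perform the shortest sequence of toric blow-ups that introduces the ray $(r,s)$. The exceptional set is a $(-1)$-curve $e$ with a chain on each side. The proper transform of the cusp meets it once, in $e$.

Let $\epsilon_j$ be the total transforms of the blown-up points, and let $m_j$ be the multiplicities of the cusp at these points. Then $1\leq m_j\leq s$ and $\sum m_j^2=rs$. On
\[
\mathcal H=\Z F\oplus\textstyle\bigoplus_j\Z\epsilon_j
\]
declare $F$ to be orthogonal to everything, and define homomorphisms $B$ and $c_1$ by
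\[
B(F)=q,\quad B(\epsilon_j)=m_j,\qquad c_1(F)=2,\quad c_1(\epsilon_j)=1.
\]
The two coordinate axes meet the cusp with multiplicities $r$ and $s$. Let $\lambda_r,\lambda_s\in\bigoplus\Z\epsilon_j$ be their proper transforms minus their total transforms. Then $B(\lambda_r)=-r$ and $B(\lambda_s)=-s$. We use three models:
\[
\begin{array}{lll}
\text{I.}&(r,s)=(a,b),& V=F+\lambda_r+\lambda_s;\\
\text{II.}&(r,s)=(q+b,b),& V=F+\lambda_r-\lambda_s;\\
\text{III.}&(r,s)=(q,s),& V=F+\lambda_r.
\end{array}
\]
In I and II we assume $b\geq2$. In III we choose $s$ so that an automorphism of $\Z^2$ takes $(0,1)$ to $\alpha$ and $(q,s)$ to $v_0=(1,0)$. In III we also blow up once more, where the proper transform of the cusp meets the exceptional set, and we let $e$ denote the new curve. In every model, $\mathcal C$ is the set of exceptional curves other than $e$.

\begin{lem}\label{models}
The set $\mathcal C\cup\{V\}$ is a basis of $\Lambda=\ker B$. Up to signs, it is the plumbing basis of $X_1$ in model {\rm I}, and of $X_2$ in models {\rm II} and {\rm III}. The class of $e$ in $\Lambda^*/\Lambda=H_1(L)$ is $\pm dq\mu$ in {\rm I} and {\rm II}, and $\pm q\mu$ in {\rm III}.
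\end{lem}

\pf The set $\mathcal C\cup\{V,e\}$ is a basis of $\mathcal H$. We have $B(e)=1$, and $B$ vanishes on the other basis elements. So $\Lambda$ has the stated basis. It has index $q$ in $\mathcal H/F$, and hence determinant $q^2$. It contains no vector of square $-1$, because $0<m_j<q$.

In I and II, $V$ joins the two chains at their ends farthest from $e$. By \eqref{types}, these are the chains resolving the two cones on either side of $v_1$ (for I) or of $v_2$ (for II). The central weight is fixed by the determinant. All weights are at most $-2$, so we have the minimal resolution. The class $e$ meets only the two end spheres, so it represents $\pm\mu\pm\mu'$. It has order $q$, and $\mu+\mu'$ does not. So it is $\pm(\mu-\mu')=\pm dq\mu$.

In III, regard the first axis as a fiber of $\C\times\C P^1$, so that $V$ is its proper transform. Then $\mathcal C\cup\{V\}$ is a chain with a central sphere of ray $v_0$. The chains on its two sides resolve $\langle\alpha,v_0\rangle$ and $\langle v_0,-\alpha\rangle$. A shear fixing $v_0$ takes $-\alpha$ to $-\beta$, so again we have the minimal resolution. Here $e$ meets only the central sphere, whose meridian $v_0$ has class $\pm q\mu$. \done

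\subsection{Cusps}

In the first case we assign model III to $E_2$. In the second case we assign model I to $E_1$ and model II to $E_2$.

\begin{thm}\label{cusp}
For suitable symplectic forms on the fillings, each half $E_i$ with an assigned model can be blown down symplectically, away from the neck, to a manifold $\bar E_i$ with $H_2(\bar E_i)=\Z F$. The disc $B_i$ becomes a symplectic disc $\bar B_i$ which is embedded and smooth except at one point $p_i$, where it is an $(r,s)$ cusp.

In model {\rm III} there is also a symplectic sphere $\bar V$ of class $F$ which meets $\bar B_2$ only at $p_2$, as the tangent axis of the cusp.
\end{thm}

\pf \emph{Step 1: $H_2(E_i)$ is the model lattice.} The group $H_2(X_i)$ is the kernel of intersection with $B$ on $H_2(E_i)$. It has index $q$ in $H_2(E_i)/F$. A class meeting $B$ once maps to $\pm[K]$ in $H_2(X_i)^*/H_2(X_i)=H_1(L)$.

This cyclic group has only one subgroup of order $q$. So the isometry $\Lambda\cong H_2(X_i)$ of Lemma~\ref{models} extends to an isometry $\mathcal H/F\cong H_2(E_i)/F$. By the last assertion of that lemma, after an overall change of sign it preserves $B$ modulo $q$.

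Send each $\epsilon_j$ to the exceptional lift of its image. By \eqref{range}, this lift meets $B$ exactly $m_j$ times. We obtain an isometry $\mathcal H\cong H_2(E_i)$ preserving $F$, $B$ and $c_1$. It takes $\mathcal C\cup\{V\}$ to the suitably oriented plumbing spheres.

\smallskip
\emph{Step 2: The chains can be made symplectic.} In I and II consider the two chains in $\mathcal C$. In III consider the single chain $\mathcal C\cup\{V\}$. Their handles form disjoint Stein subdomains of $X_i$, each diffeomorphic to the minimal resolution of a cyclic quotient singularity.

By Step 1, $c_1$ agrees with the first Chern class of that resolution. So the two tight contact structures on its boundary have the same Spin$^c$ structure, and are isotopic. Replace each Stein subdomain by a convex K\"ahler neighborhood of the exceptional curves of the resolution. The smooth manifold and the class $c_1$ are unchanged, and the chains are now symplectic.

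\smallskip
\emph{Step 3: The class $e$ is a sphere.} Choose a tame $J$ making the chains, $B$ and the spheres of the neck holomorphic, and generic elsewhere. The exceptional class $e$ is represented by a stable $J$-curve of genus zero. Since $e\cdot F=0$ and $e\cdot B=1$, this curve misses the neck and lies in $E_i$.

Consider a simple curve underlying one of its components, and suppose it is not in a chain. It has $c_1\geq1$ by genericity, so by adjunction its class is some $\epsilon_j$ or $F-\epsilon_j$. Each of these classes meets $B$ positively. So there is exactly one such component, and it has multiplicity one.

Comparing coefficients of $F$, we get $e=\epsilon_j+\sum_{C\in\mathcal C}n_CC$ with $n_C\geq0$. But $\epsilon_j$ is itself a non-negative combination of $e$ and the elements of $\mathcal C$. Hence all $n_C=0$, and $e$ is an embedded $J$-sphere.

All intersection numbers among $e$, $B$ and the chain spheres are now realized geometrically, and they are those of the model. Perturb the intersections to be orthogonal and undo the blow-ups (see \cite{GoS} for symplectic blow-down of singular curves). \done

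From now on $J$ is a tame almost complex structure on the blown-down manifold with the following properties. It is standard near the cusps. It makes the image $\bar B$ of $B$ holomorphic, and also $\bar V$ if present. On the neck it is independent of $\sigma$, preserves the spheres, and takes $\partial_\sigma$ to the suspension vector field.

Through every point there is a stable curve of class $F$. In $\bar E_i$ such a curve cannot cross the neck, and it cannot be reducible because $H_2(\bar E_i)=\Z F$. So these curves are the fibers of a smooth sphere bundle $\pi:\bar E_i\to D_i$. The base is a disc, since $\bar E_i$ is simply connected. By positivity of intersections, $\pi:\bar B_i\to D_i$ is a branched covering of degree $q$.

\section{Reducing the Solutions to Torus Knots}

\subsection{The First Case}

\begin{thm}\label{first}
If $[K]=\pm q\mu$, then $K^*$ is a torus knot and $K$ is simple.
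\end{thm}

\pf The sphere $\bar V$ is a fiber of $\pi$ that meets $\bar B_2$ in one point. By the Riemann--Hurwitz formula, $\bar B_2\to D_2$ has no other branch point. So for every disc $D\subset D_2$ about $\pi(\bar V)$, the space $\pi^{-1}(D)\bs(\bar V\cup\bar B_2)$ is homotopy equivalent to $M$.

The sphere $\bar V$ has a second neighborhood basis. Each member is the union of a round ball about $p_2$ and a thin tube about the rest of $\bar V$. After $\bar V\cup\bar B_2$ is removed, each member retracts onto the exterior $M_0$ of the $(q,s)$ torus knot in $\sts$.

Within either basis, the inclusions are homotopy equivalences of the complements. Interleaving the two bases gives $\pi_1(M)\cong\pi_1(M_0)$. This group has nontrivial center, so $M$ is Seifert fibered. Now apply Lemma~\ref{nonhyp}. \done

\subsection{Two Sections in the Second Case}

We assume the second case until the proofs of Theorems~\ref{A} and~\ref{B}. Thus $M$ is hyperbolic. Put $\bar E=\bar E_1\cup\bar E_2$.

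\begin{lem}\label{product}
There is a diffeomorphism $(\pi,\upsilon):\bar E\to S^2\times S^2$ such that the fibers of $\upsilon$ are $J$-holomorphic and meet $\bar B$ with total multiplicity $b$.
\end{lem}

\pf The manifold $\bar E$ is a sphere bundle over $S^2$, with
\[
\bar B\cdot F=q,\qquad \bar B^2=ab+(q+b)b=2qb.
\]
If the bundle were nontrivial, its exceptional class would meet $\bar B$ in $b-q/2<0$ points. This is impossible, as $\bar B$ is irreducible and has positive square.

So the bundle is trivial. Its section class $H$ of square zero satisfies $H\cdot\bar B=b$. A reducible stable curve of class $H$ would contain a section of class $H-kF$ with $k\geq1$. But $(H-kF)\cdot\bar B=b-kq<0$. Hence the curves of class $H$ are all smooth, and they form the second ruling. \done

Let $\Sigma_x$ and $\Sigma_z$ be the fibers of $\upsilon$ through $p_1$ and $p_2$. Both cusps have multiplicity $b$. So each of these spheres meets $\bar B$ only at its own cusp, transversely to the tangent line there. In particular they are distinct, and we may take them to be $\upsilon=0$ and $\upsilon=\infty$.

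Let $x$ and $z$ be their intersections with a level of the neck, and let $h$ be the framing of either curve given by $\upsilon$. The link $K^*\cup x\cup z$ is independent of the level up to isotopy. The winding number of $\upsilon$ along $K^*=\partial\bar B_1$ is $\bar B_1\cdot\Sigma_x=b$.

\begin{lem}\label{orbits}
In the complement of $K^*$, the link $x\cup z$ is isotopic to the pair of fixed orbits of $f$.
\end{lem}

\pf Let $S\to\infty$, keeping $J$ fixed outside the neck. On the neck each of the two spheres is the graph of a solution $\psi(\sigma,t)$ of Floer's equation for $g$. Its area there is the length of the neck plus $\iint|\partial_t\psi|^2$, where $\partial_t$ is the covariant derivative along the suspension flow. Its total area is $S$ plus a constant. So the integral is bounded independently of $S$.

Hence there is a level on which $\int|\partial_t\psi|^2dt$ is as small as we please for both spheres. On that level $x$ and $z$ are $C^0$-close to orbits of period one. So each is a section contained in $U_1$ or in $U_2$, and is isotopic there to the core.

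If both lay in the same $U_j$, the winding number of $\upsilon$ along $K^*$ would be divisible by $q$. It equals $b$, so they lie in different neighborhoods. \done

\subsection{Surgery on the Fixed Orbits}

Let $W_1$ be $\bar E_1$ minus a thin product neighborhood of $\Sigma_z$, and let $W_2$ be $\bar E_2$ minus one of $\Sigma_x$. These are $4$-balls.

The sphere $\partial W_1$ is obtained from $\sts$ by $h$-surgery on $z$. Call the dual knot $z^*$. Then $x\cup z^*$ is a positive Hopf link, and $K^*$ links its components $b$ and $q$ times respectively. The framing $h$ is the Seifert framing of $x$, and $0$-surgery on $z^*$ restores $\sts$. The same statements hold for $z\cup x^*$ in $\partial W_2$.

We write $T_{r,s}$ for the positive torus knot. Its \emph{axes} are the boundaries of the coordinate axes.

\begin{thm}\label{torus}
In $\partial W_1$, the link $K^*\cup x$ consists of $T_{a,b}$ and its axis of linking number $b$. The knot $z^*$ is a section of the fibration of the exterior of this link by discs with $b$ holes. In $\partial W_2$, the knot $K^*$ is $T_{q+b,b}$. In both spheres $m$ is the cabling slope $rs$.
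\end{thm}

\pf We give the proof for $W_1$; the proof for $W_2$ is the same with $x$ and $z$ exchanged. The argument is Gordon's for ribbon concordances \cite{Go}, applied to a different fibration.

Let $G_1$ be the exterior of $K^*\cup x$ in $\partial W_1$. Apply Theorem~\ref{annular} to the class of $\arg\upsilon$, using Lemma~\ref{orbits}. The resulting fibration has boundary slope $h$ on $z$. So it extends over $G_1$, with $z^*$ as a section. It extends further over $K^*$, to a fibration of the solid torus $\partial W_1\bs x$. Hence the fiber in $G_1$ is a disc with $b$ holes.

Let $G_0$ be the exterior of the link of $\bar B_1\cup\Sigma_x$ at $p_1$. This link consists of $T_{a,b}$ and the stated axis. So $G_0$ also fibers with fiber a disc with $b$ holes. Removing a small ball about $p_1$ from $W_1$ gives a concordance between the two links. Let $Z$ be its exterior, so that $Z\simeq W_1\bs(\bar B_1\cup\Sigma_x)$.

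We claim that $\pi_1(G_1)\to\pi_1(Z)$ is onto. Loops can be pushed off the finitely many fibers of $\pi$ that contain branch points. What remains is a fiber bundle with a section in $\partial W_1$. Its fundamental group is generated by that section and a fiber over $\partial D_1$, and both of these lie in $G_1$. This proves the claim.

Let tildes denote the infinite cyclic covers given by linking with $x$. Since $H_*(Z,G_i)=0$, the modules $H_*(\wt Z,\wt G_i;\Q)$ are torsion over $\Q[T^{\pm1}]$. The claim gives $H_1(\wt Z,\wt G_1;\Q)=0$. By duality, $H_2(\wt Z,\wt G_0;\Q)=0$. Thus $H_2(\wt Z;\Q)=0$, and we have maps
\[
H_1(\wt G_0;\Q)\hookrightarrow H_1(\wt Z;\Q)\twoheadleftarrow H_1(\wt G_1;\Q).
\]
The outer groups both have dimension $b$, so both maps are isomorphisms.

By Stallings \cite{St}, a homomorphism from a free group that is an isomorphism on $H_1(-;\Q)$ and onto on $H_2(-;\Q)$ is injective. So both $\pi_1(G_i)$ inject into $\pi_1(Z)$, and $\pi_1(G_1)\cong\pi_1(Z)$. We obtain a $\pi_1$-injective map $G_0\to G_1$ which restricts on the boundary to a homeomorphism preserving meridians and longitudes. By Waldhausen \cite{Wa} it is homotopic to a homeomorphism. Hence the two links are the same.

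Finally, $m$ is the framing that extends over the resolved disc $B_1$. It therefore exceeds the Seifert framing by $\sum m_j^2=rs$. \done

\section{The Position of the Remaining Curve}

To recover $M$ we must find $z^*$. So far we have used only the Floer homology and the fillings of $L$. We now use the fact that $x$ and $z$ are knots in a known lens space with known reducible surgeries.

\subsection{Restrictions from a Reducible Surgery}

Let $(\alpha',v,\beta')$ have type $(r,s)$ with $s\geq2$. Let $Y$ be the result of $rs$-surgery on $T_{r,s}$. It bounds the complement of the resolved cusp in the blown-up ball. This complement is the boundary sum of the plumbings on the two chains, so
\[
Y=Y(\alpha',v)\,\#\,Y(v,\beta').
\]
The axes of $T_{r,s}$ are cores of the two summands.

Let $k_0$ be the connected sum of the axes, with either relative orientation. It is dual to the surface-framed surgery on the torus knot $v\subset Y(\alpha',\beta')$. The dual framing on $k_0$ has rational self-linking number $-|\alpha'\wedge\beta'|/rs$.

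\begin{thm}\label{reducible}
Let $k\subset S^3\bs T_{r,s}$ be a knot with linking number $r\pm s$. Let $n$ satisfy $(r\pm s)^2-nrs=|\alpha'\wedge\beta'|$. Suppose that $(rs,n)$-surgery on $T_{r,s}\cup k$ gives the oriented manifold $Y(\alpha',\beta')$. Then an orientation-preserving homeomorphism of $Y$ takes the framed knot $k$ to the framed knot $k_0$.
\end{thm}

The use of the Casson--Walker invariant below is close to that in \cite{WY}. The count of Scharlemann cycles follows ideas in \cite{HM,GL}.

\smallskip
\pf Choose the relative orientation so that $k_0$ is homologous to $k$. Both knots generate $H_1(Y)=\Z/rs$, and their framings have the same self-linking number $n-(r\pm s)^2/rs$. Their exteriors $N$ and $N_0$ have first homology $\Z$, and each has a lens space filling. So both are irreducible.

\smallskip
\emph{Step 1: The Alexander polynomials agree.} Let $\Delta$ and $\Delta_0$ be the symmetric Alexander polynomials of $N$ and $N_0$, with value $1$ at $T=1$. The manifold $N_0$ is Seifert fibered over a disc with fibers of orders $r$ and $s$. So $\Delta_0$ is the polynomial of $T_{r,s}$.

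Computing the Reidemeister torsion of $Y$ from each exterior \cite{Tu} gives
\[
\Delta\equiv\pm T^j\Delta_0\pmod{1+T+\dots+T^{rs-1}}.
\]
Evaluating at $1$ shows that the sign is positive and that the congruence holds modulo $T^{rs}-1$. Differentiating at $1$ gives $j\equiv0\pmod{rs}$.

In Walker's surgery formula \cite{Wk}, the difference of the invariants of two fillings is a term depending only on homological data plus a nonzero multiple of $\Delta''(1)$. The manifolds $N$ and $N_0$ have two fillings in common, with the same homological data. So $\Delta''(1)=\Delta_0''(1)$.

By Theorem~\ref{RR}($i$), $\Delta/(1-T)=\sum_{i\in I}T^i$ for a set $I\subset\Z$. The corresponding set $I_0$ for $\Delta_0$ is a translate of the semigroup generated by $r$ and $s$. So $I_0$ meets each residue class modulo $rs$ in a half-line.

The Laurent polynomial $(\Delta-\Delta_0)/(1-T)$ vanishes at every $rs$-th root of unity. So in each residue class, $I\bs I_0$ and $I_0\bs I$ have the same number of elements, and all elements of the first set are smaller than all elements of the second. The derivative of this Laurent polynomial at $1$ also vanishes, so $I\bs I_0$ and $I_0\bs I$ have the same sum. Therefore $I=I_0$.

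By Theorem~\ref{RR}($iii$), $N$ contains an incompressible surface $\Phi$ with connected boundary and $\chi(\Phi)=r+s-rs$. Its boundary meets the meridian of $k$ in $rs$ points.

\smallskip
\emph{Step 2: A reducing sphere meets $k$ twice.} Let $Q$ be a reducing sphere of $Y$ meeting $k$ in the least possible number $\nu$ of points. This number is even and positive. Isotope $\Phi$ so that its arcs and circles of intersection with $Q\cap N$ are essential in both surfaces. Label the points of $Q\cap k$ by $1,\dots,\nu$ in order along $k$.

Each label occurs $rs$ times on $\partial\Phi$. By orientability, the ends of an arc have different labels. Give the corner between labels $i$ and $i+1$ the number $i$, for $1\leq i\leq\nu$. Traverse the boundary of each face of $\Phi$ in the direction of $\partial\Phi$, and call an arc an \emph{ascent} of the face if it leads to a corner with a larger number.

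An arc with an end labeled $1$ is never an ascent. Every other arc is an ascent on exactly one of its sides. Hence
\[
r+s=\chi(\Phi)+rs=\sum_{\text{faces }D}\big(\chi(D)-\#\{\text{ascents of }D\}\big).
\]
So at least $r+s$ faces are discs without ascents. All corners of such a face have the same number, so it is bounded by a Scharlemann cycle. A Scharlemann cycle gives a lens space summand whose order is its length, so the length is $r$ or $s$. Thus at most $r$ of these faces use any one corner number.

Suppose $\nu\geq4$. Then there are two Scharlemann cycles on different pairs of labels. Their graphs in $Q$ lie in discs having at most one point of $k$ in common. One of these discs therefore contains $\nu'\leq\nu/2$ points of $k$.

Take a regular neighborhood of this disc, the face, and the arc of $k$ between the two labels. It is a punctured lens space, so its boundary is a reducing sphere. That sphere meets $k$ in $2\nu'-2<\nu$ points, a contradiction. So $\nu=2$.

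\smallskip
\emph{Step 3: Both summands are cores.} Now $k$ is a connected sum of knots in the two lens spaces. There are at least $r+s$ disc faces, and at most $r$ on either side of $Q$. So both summands have compressible exterior, and both are cores.

A core of an oriented lens space is determined up to orientation-preserving homeomorphism by its order and its self-linking number modulo $1$. So $(Y,k)\cong(Y,k_0)$. The framings correspond because their self-linking numbers agree. \done

\subsection{Restrictions from Twisting about $x$}

Let $G$ be the exterior of $T_{a,b}\cup x$ in $\partial W_1$. It is Seifert fibered over an annulus, with one exceptional fiber $y$ of order $b$. Cutting along the cabling annulus gives
\[
\pi_1(G)=\pi_1(\partial N(x))*_{\langle y^b\rangle}\langle y\rangle,\qquad \pi_1(G)/\langle y^b\rangle=\Z*\Z/b.
\]

\begin{thm}\label{second}
In the second case, the pair $(L,K)$ is determined up to homeomorphism by $q$ and $d$.
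\end{thm}

\pf We first identify $x$ as a knot in $L$. In $\partial W_2$, the knot $x^*$ links $T_{q+b,b}$ exactly $q=(q+b)-b$ times. Surgery with slopes $((q+b)b,0)$ gives $Y(\alpha,-\beta)$. Apply Theorem~\ref{reducible} to the triple $(-\beta,v_2,\alpha)$. It shows that $x\subset L$ is the torus knot $v_2$ up to homeomorphism, and that $h$ is its surface framing.

Now perform $(-1/n)$-surgery on $x$ in $\partial W_1$, where $n\geq0$. The knot $K^*$ becomes $T_{r,b}$ with $r=a+nb$, and $m$ is still its cabling slope. The knot $z^*$ now has linking number $r+b$ with it, and has framing $n$.

Let $L_n$ be the result of $(rb,n)$-surgery on this link. Its first homology has order
\[
(r+b)^2-nrb=q^2+nb(q+b).
\]
On the other hand, $L_n$ is obtained from $L$ by a surgery on $v_2$ which twists the Heegaard torus $\pm n$ times. This replaces $\alpha$ by $\alpha\pm nb\,v_2$, and the order of the homology fixes the sign. So
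\[
L_n=Y(\alpha+nb\,v_2,\ \beta).
\]
By \eqref{types}, Theorem~\ref{reducible} applies to $z^*$. Thus $z^*$ is a connected sum of cores in the $rb$-surgery on $T_{r,b}$.

It follows that the image of $z^*$ in $\Z/r*\Z/b$ has cyclically reduced length two. This holds for arbitrarily large $r$. A cyclically reduced word in $\Z*\Z/b$ stays cyclically reduced in $\Z/r*\Z/b$ when $r$ is large. So $z^*$ has cyclically reduced length two in $\Z*\Z/b$.

Hence $z^*$ is conjugate in $\pi_1(G)$ to $\xi y^j$ for some $\xi\in\pi_1(\partial N(x))$ and $j\in\Z$. Two elements of this form are equal if they are homologous. The homology class of $z^*$ is given by its linking numbers $q$ and $1$ with $K^*$ and $x$. So its free homotopy class in $G$ is determined.

By Theorem~\ref{torus}, $z^*$ is a section of a fibration of $G$. This fibration is determined up to isotopy by its cohomology class. Freely homotopic sections of a surface bundle over the circle are isotopic. So the link $K^*\cup x\cup z^*$ depends only on $a$ and $b$. The pair $(L,K)$ is recovered from it by $0$-surgery on $z^*$ and $ab$-surgery on $K^*$. \done

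\noindent\textbf{Proof of Theorem~\ref{A}.} By Theorem~\ref{classes} there are two cases, and Theorem~\ref{first} settles the first. In the second case, Theorem~\ref{second} applies both to $K$ and to the simple knot in its homology class. So a homeomorphism of $L$ takes that simple knot to $K$. Hence $K$ is simple, and $K^*$ is doubly primitive. \done

\noindent\textbf{Proof of Theorem~\ref{B}.} The two simple knots are strongly invertible. The branch sets of their two fillings are the four-plat \cite{HR} and the unlink \cite{To}. So they give solutions. By Theorem~\ref{A}, the cover $\wt O$ of any solution, with its two slopes, is one of these. It remains to show that the covering involution is unique up to a conjugation preserving the slopes. It acts as $-1$ on $H_1(\partial M)$.

In the first case the involution preserves a Seifert fibration \cite{MS} and reflects the base disc. The two exceptional fibers have opposite invariants with denominator $q\geq3$, so they cannot be exchanged. Hence $O$ is the sum of the two rational tangles given by these invariants.

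In the second case, the Orbifold Theorem \cite{BLP} lets us assume that two given covering involutions are isometries. Their product acts trivially on $H_1(\partial M)$, and so preserves the co-oriented fibration. By uniqueness of the pseudo-Anosov representative, it is isotopic to a periodic symmetry $\iota$ of the suspension flow.

The map $\iota$ preserves $x\cup z$ and extends over $L$. In $L$ the exteriors of $x$ and $z$ have exceptional fibers of orders $(q+b,b)$ and $(a,b)$. So $\iota$ preserves each of $x$ and $z$. It therefore extends to a periodic map of $G$ preserving the oriented curve $z^*$.

This map preserves a Seifert fibration of $G$ \cite{MS}. On the base annulus it preserves the orientation, the cone point and both boundary circles, so it acts there as the identity. If $\iota$ were nontrivial, a power of prime order would either fix $z^*$ pointwise or rotate it. Then $z^*$ would be the exceptional fiber, or would be a proper power in $\Z*\Z/b$. Neither is possible for a word of cyclically reduced length two. So $\iota$ is trivial, and the two isometries agree. \done

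\section{Conclusion and Open Questions}

We have found every band surgery between $b(q^2,dq+1)$ and the unlink, and every knot in $\sts$ with a longitudinal surgery to its double branched cover. Read backwards, the equations describe the fusion of two unlinked circles, so Theorem~\ref{B} also lists all the ways in which one integration event can produce these four-plats. For $d\not\equiv\pm1\pmod q$, the usual assumption that $O$ is a sum of rational tangles misses exactly one solution.

Two questions remain. The first concerns the other lens spaces on Lisca's list. Section 4 and the construction of $E$ apply to all of them. But Theorem~\ref{cusp} needs the plumbing to become symplectic after a single sphere is removed, and Section 7 needs both fixed orbits to yield torus knots. These conditions do not hold in general. Can they be relaxed?

The second is the Berge Conjecture in $S^3$. There the fiber is not planar, and the curves that play the roles of $x$ and $z$ are periodic orbits of higher period. Does Floer homology single out these orbits, as it does the fixed points in Theorem~\ref{twofix}?

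\begin{table}[h]
\begin{tabular}{||c|c|l|l||}\hline\hline
$\pm[K]$ & Cusps & Where determined & Solution\\ \hline\hline
$q\mu$ & $(q,s)$ & Theorem \ref{first} & 1 (Seifert fibered)\\ \hline
$dq\mu$, $b\geq2$ & $(a,b)$, $(q+b,b)$ & Theorems \ref{torus}, \ref{second} & 2 (hyperbolic)\\ \hline
any other & & Theorem \ref{classes} & none\\ \hline\hline
\end{tabular}
\medskip
\caption{Knots in $L(q^2,dq+1)$ with a longitudinal $\sts$ surgery.}
\end{table}

\begin{thebibliography}{99}
\bibitem{BBL} K.~Baker, D.~Buck and A.~Lecuona, \emph{Some knots in $S^1\times S^2$ with lens space surgeries}, Comm. Anal. Geom. 24 (2016).
\bibitem{BDH} K.~Baker, B.~Doleshal and N.~Hoffman, \emph{On manifolds with multiple lens space fillings}, Bol. Soc. Mat. Mex. 20 (2014).
\bibitem{BLP} M.~Boileau, B.~Leeb and J.~Porti, \emph{Geometrization of 3-dimensional orbifolds}, Ann. of Math. 162 (2005).
\bibitem{BV} D.~Buck and C.~Verjovsky Marcotte, \emph{Tangle solutions for a family of DNA-rearranging proteins}, Math. Proc. Cambridge Philos. Soc. 139 (2005).
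\bibitem{BV2} D.~Buck and C.~Verjovsky Marcotte, \emph{Classification of tangle solutions for integrases, a protein family that changes DNA topology}, J. Knot Theory Ramifications 16 (2007).
\bibitem{Ce} R.~Cebanu, \emph{A generalisation of property ``R''}, Ph.D. thesis, UQAM, 2012.
\bibitem{CGLS} M.~Culler, C.~Gordon, J.~Luecke and P.~Shalen, \emph{Dehn surgery on knots}, Ann. of Math. 125 (1987).
\bibitem{DS} I.~Darcy and D.~W.~Sumners, \emph{Rational tangle distances on knots and links}, Math. Proc. Cambridge Philos. Soc. 128 (2000).
\bibitem{El} Y.~Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. 8 (2004).
\bibitem{ES} C.~Ernst and D.~W.~Sumners, \emph{A calculus for rational tangles: applications to DNA recombination}, Math. Proc. Cambridge Philos. Soc. 108 (1990).
\bibitem{Et} J.~Etnyre, \emph{Planar open book decompositions and contact structures}, Int. Math. Res. Not. (2004).
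\bibitem{Fra} J.~Franks, \emph{Generalizations of the Poincar\'e--Birkhoff theorem}, Ann. of Math. 128 (1988).
\bibitem{Fri} D.~Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).
\bibitem{GS} P.~Ghiggini and G.~Spano, \emph{Knot Floer homology of fibred knots and Floer homology of surface diffeomorphisms}, arXiv:2201.12411.
\bibitem{GoS} M.~Golla and L.~Starkston, \emph{The symplectic isotopy problem for rational cuspidal curves}, Compos. Math. 158 (2022).
\bibitem{Go} C.~Gordon, \emph{Ribbon concordance of knots in the 3-sphere}, Math. Ann. 257 (1981).
\bibitem{GL} C.~Gordon and J.~Luecke, \emph{Reducible manifolds and Dehn surgery}, Topology 35 (1996).
\bibitem{Gr} J.~Greene, \emph{The lens space realization problem}, Ann. of Math. 177 (2013).
\bibitem{GLL} J.~Greene, S.~Liang and J.~Luecke, \emph{Genus zero simple knots}, arXiv:2611.13440.
\bibitem{HM} C.~Hayashi and K.~Motegi, \emph{Only single twist on unknots can produce composite knots}, Trans. Amer. Math. Soc. 349 (1997).
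\bibitem{He} M.~Hedden, \emph{On Floer homology and the Berge conjecture on knots admitting lens space surgeries}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{HP} M.~Hedden and O.~Plamenevskaya, \emph{Dehn surgery, rational open books and knot Floer homology}, Algebr. Geom. Topol. 13 (2013).
\bibitem{HR} C.~Hodgson and J.~H.~Rubinstein, \emph{Involutions and isotopies of lens spaces}, Lecture Notes in Math. 1144 (1985).
\bibitem{Ho} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).
\bibitem{JG} B.~Jiang and J.~Guo, \emph{Fixed points of surface diffeomorphisms}, Pacific J. Math. 160 (1993).
\bibitem{LMP} T.~Li, Y.~Moriah and T.~Pinsky, \emph{Tunnel number one knots satisfy the Berge conjecture}, Geom. Topol. 29 (2025).
\bibitem{Li} P.~Lisca, \emph{Lens spaces, rational balls and the ribbon conjecture}, Geom. Topol. 11 (2007).
\bibitem{Mc} D.~McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).
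\bibitem{MS} W.~Meeks and P.~Scott, \emph{Finite group actions on 3-manifolds}, Invent. Math. 86 (1986).
\bibitem{Ni} Y.~Ni, \emph{Knot Floer homology and fixed points}, arXiv:2201.10546.
\bibitem{NV} Y.~Ni and F.~Vafaee, \emph{Null surgery on knots in L-spaces}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem{RR} J.~Rasmussen and S.~D.~Rasmussen, \emph{Floer simple manifolds and L-space intervals}, Adv. Math. 322 (2017).
\bibitem{SS} M.~Schmalian and S.~Sivek, \emph{Lens space surgeries on knots of small genus}, arXiv:2609.39260.
\bibitem{Si} J.-C.~Sikorav, \emph{Approximation of a volume-preserving homeomorphism by a volume-preserving diffeomorphism}, preprint, 2007.
\bibitem{St} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965).
\bibitem{To} J.~Tollefson, \emph{Involutions on $S^1\times S^2$ and other 3-manifolds}, Trans. Amer. Math. Soc. 183 (1973).
\bibitem{Tu} V.~Turaev, \emph{Torsions of 3-dimensional manifolds}, Birkh\"auser, 2002.
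\bibitem{Wa} F.~Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).
\bibitem{Wk} K.~Walker, \emph{An extension of Casson's invariant}, Ann. of Math. Studies 126 (1992).
\bibitem{We} C.~Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216 (2018).
\bibitem{WY} Z.~Wu and J.~Yang, \emph{Surgeries between lens spaces of type $L(n,1)$ and the Heegaard Floer $d$-invariant}, arXiv:2504.02325.
\end{thebibliography}

\end{document}
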